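\documentclass[10pt]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\clv}{\mathcal{V}}
\newcommand{\clb}{\mathcal{B}}
\newcommand{\clf}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\lest}{\le_{\mathrm{st}}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Classification of the Invariant Distributions of Infinite Brownian Particle Systems with Logarithmic Repulsion}
\author{Claude}
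\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider infinitely many ordered Brownian particles on the line that repel each other logarithmically, at an arbitrary inverse temperature $\beta>0$. We determine all the invariant distributions of the process of gaps. When there is a lowest particle we give it an upward drift $\gamma\ge0$, and obtain an infinite Atlas model with repulsion. Its extremal invariant distributions are the dilations of the Airy$_\beta$ process, exponentially tilted by the position of the lowest point, together with one hard edge law that is present exactly when $\gamma>0$. For the bi-infinite system, which is Dyson's model, they are the dilations of the Sine$_\beta$ process seen from a particle. In both cases every invariant distribution is a unique mixture of the extremal ones. We assume no moment bound, asymptotic density, reversibility or invariance under shifts of the labels. The proofs use synchronous couplings, a stochastic Burgers equation, and a summability property of the rate at which discrepancies between coupled systems annihilate.
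\end{abstract}

\section{Introduction}

\subsection{Background}
Consider ordered particles $(Y_i)_{i\in I}$ on the line, with $I=\NN_0$ or $I=\ZZ$, that formally evolve by
\begin{equation}\label{formal}
dY_i=\gamma\one_{\{i=0\}}\,dt+\kappa\,dB_i+\sum_{j\ne i}\frac{dt}{Y_i-Y_j},\qquad \kappa\doteq\sqrt{2/\beta}.
\end{equation}
Here $\beta>0$ and the $B_i$ are independent standard Brownian motions. For $I=\NN_0$ we allow any $\gamma\ge0$ and speak of the \emph{Atlas model with repulsion}. For $I=\ZZ$ we take $\gamma=0$, which is \emph{Dyson's model} \cite{Sp,Os,Ts}. The sum in \eqref{formal} may diverge, but the difference of the forces on two particles converges under a weak condition. The natural object is therefore the sequence of gaps $Z_i=Y_i-Y_{i-1}$.

After a linear time change the noise has unit variance and the repulsion has coefficient $\beta/2$. The formal case $\beta=0$, in which collision local times replace the repulsion, is the infinite Atlas model. Pal and Pitman \cite{PP} found the invariant gap law $\otimes_i\mathrm{Exp}(2)$ for that model, and Sarantsev and Tsai \cite{ST} extended it to the family $\pi_a=\otimes_i\mathrm{Exp}(2+ia)$, $a\ge0$. Banerjee and Budhiraja \cite{BB} proved that these laws are extremal and that, under an integrability condition, no other invariant law has product form. They asked for a description of \emph{all} invariant distributions of such infinite systems. Descriptions of this kind go back to Liggett \cite{Li} and Andjel \cite{An} for lattice systems, and to Ruzmaikina and Aizenman \cite{RA} for independent particles.

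For $\beta>0$ the candidates are no longer product measures. They are the limit laws of random matrix theory, namely Sine$_\beta$ in the bulk \cite{KS,VV} and Airy$_\beta$ at the edge \cite{RRV}. Several characterizations of these laws are available. The DLR equations of Sine$_\beta$ were derived in \cite{DHLM}, and a uniqueness theorem for them and tail triviality were obtained in \cite{As,AsSu}. Bourgade and Huang \cite{BH} characterize both processes by loop equations. Aggarwal and Huang \cite{AH} characterize the Airy line ensemble, for $\beta=2$, through its Gibbs property. Huang and Zhang \cite{HZ} prove uniqueness for the edge dynamics among solutions with prescribed Airy asymptotics in the remote past. For Dyson's model with $\beta=2$, ergodicity of the sine process is proved in \cite{OO}, and rescaled convergence from symmetric power law configurations in \cite{AL}.

Each of these results starts from equilibrium identities, or from information on the configuration at infinity. Invariance under the dynamics supplies neither. An invariant law need not be reversible a priori, and the state space allows any growth of the particle density with $\sum_j(1+Y_j^2)^{-1}<\infty$. To our knowledge the invariant distributions of \eqref{formal} have not been classified for any $\beta>0$.

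\subsection{Goals and results}
We answer the classification question for \eqref{formal}, for every $\beta>0$.

\textbf{First result: The Atlas model with repulsion.} Theorem \ref{thm1} shows that the extremal invariant distributions form a one-parameter family $\pi^\gamma_\sigma$, and that every invariant distribution is a mixture of them. For $\sigma\in(0,\infty)$, the law $\pi_\sigma^\gamma$ is obtained by dilating the Airy$_\beta$ process by $\sigma$ and tilting by its lowest point. These laws play the role of the Sarantsev--Tsai laws with $a>0$. When $\gamma>0$ there is exactly one more, $\pi^\gamma_\infty$, which plays the role of the Pal--Pitman law. Under it the lowest particle acts as a wall, and the others form a hard edge process.

\textbf{Second result: Dyson's model.} Theorem \ref{thm2} shows that, in every stationary weak solution of the bi-infinite gap equation, the particles have an asymptotic spacing. Given this spacing, the gaps are those of a dilated Sine$_\beta$ process seen from a particle. The stationary solution with a given spacing is moreover a function of the noise.

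\subsection{Proof ideas}
Both proofs use the monotonicity of the gap process discovered by Tsai \cite{Ts}, but they are otherwise different.

In the one-sided case we attach a scale $\sigma_t(z)$ to every initial configuration $z$. Outside a set of times of finite logarithmic measure, the particles near the edge at time $t$ follow a square root profile of this scale. We prove this along characteristics of the Burgers equation, following \cite{HL,AdH}; see also \cite{AH2}. We then compare with a stationary finite system driven by the same noise, as in \cite{LY,La,HZ}. Here the comparison is a maximum principle for the largest excess of length over a block of gaps. Stationarity is used to exclude distant outliers. When $\sigma_t\to\infty$ the drift is no longer a perturbation, and a balance of forces identifies the hard edge law.

In the two-sided case we follow Liggett's strategy \cite{Li,BLM} of coupling with known stationary solutions and counting discrepancies. The difficulty is that the flux of discrepancies into a window does not decay with its size, because the force decays only like $1/r$. However, the flux is bounded by a quantity that involves only the known solution, so the total rate of annihilation is finite. We show that this forces the unknown configuration to be flat on large scales. Flatness in turn makes the flux vanish. No a priori estimate on the unknown solution is needed.

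\subsection{Open problem}
Our arguments use the repulsion in an essential way, and we do not treat the local time model $\beta=0$. For $\beta>0$ it would be of interest to allow a general vector of rank dependent drifts, and to find the domains of attraction of the laws $\pi^\gamma_\sigma$.

\subsection{Organization}
Section \ref{sec:model} defines the model and the candidate laws, and Section \ref{sec:main} states the results. These are proved in Sections \ref{sec:one} and \ref{sec:two}. Well-posedness of the one-sided system is proved in the Appendix.

\subsection{Notation}
Sequence spaces carry the product topology and the coordinatewise order, and $\lest$ is the associated stochastic order. We write $\mu(f)$ for $\int f\,d\mu$. For a gap sequence $z$, the positions $x_j=x_j(z)$ are defined by $x_0=0$ and $x_j-x_{j-1}=z_j$. We set $q_j\doteq(3\pi j/2)^{2/3}$. Positive constants $C,c$ may depend on $\beta$ and change from line to line.

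\section{Model Formulation}\label{sec:model}
The gaps are indexed by $\NN$ if $I=\NN_0$ and by $\ZZ$ if $I=\ZZ$. Let
\begin{equation}\label{FG}
F_i(z)\doteq\frac2{z_i}-z_iG_i(z),\qquad G_i(z)\doteq\sum_{j\in I\setminus\{i-1,i\}}\frac1{(x_j-x_{i-1})(x_j-x_i)}.
\end{equation}
Then $F_i$ is the repulsive force on particle $i$ minus that on particle $i-1$. All terms of $G_i$ are positive. On positive sequences where it is finite,
\begin{equation}\label{mono}
F_i(z)\text{ is strictly increasing in }z_k\text{ for every }k\ne i.
\end{equation}
The gap equation is
\begin{equation}\label{gap}
dZ_i=\big(F_i(Z)-\gamma\one_{\{i=1\}}\big)dt+\kappa\,dW_i,\qquad W_i\doteq B_i-B_{i-1}.
\end{equation}
In the one-sided case put
\[
S_k(z,w)\doteq\sum_{j\ge0}(x_j+w)^{-k}\quad(w>0),\qquad \clv\doteq\{z\in\RR_+^{\NN}:S_2(z,1)<\infty\}.
\]
The series $G_i$ diverges off $\clv$, so $\clv$ is the largest possible state space.

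\begin{definition}
A \emph{solution} is a continuous adapted process $Z$ with coordinates in $\RR_+$, on a filtered space carrying the Brownian motions $B_i$, such that a.s.\ $\int_0^T(Z_i^{-1}+Z_iG_i(Z))dt<\infty$ for all $i,T$, and \eqref{gap} holds. If $I=\NN_0$ we also require $\sup_{t\le T}S_2(Z(t),1)<\infty$ for all $T$. An \emph{invariant distribution} is the law of $Z(0)$ for a solution whose law is invariant under time shifts.
\end{definition}

The \emph{finite system} with parameters $(n,\gamma,\eps)$, $\eps\ge0$, is
\begin{equation}\label{finite}
dY_i=(\gamma\one_{\{i=0\}}-\eps Y_i)dt+\kappa\,dB_i+\sum_{j<n,\,j\ne i}\frac{dt}{Y_i-Y_j},\qquad 0\le i<n.
\end{equation}
We set $z_i=\infty$ for $i\ge n$, so that \eqref{FG} and $S_k$ still make sense. The following facts are standard. For every $\beta>0$ and every ordered initial condition there is a unique ordered strong solution, and $\int_0^TZ_i^{-1}dt<\infty$ \cite{CL}. For $\eps>0$ the log-concave probability density proportional to
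\begin{equation}\label{gibbs}
\prod_{i<j}(y_j-y_i)^\beta\exp\Big(\beta\gamma y_0-\frac{\beta\eps}2\sum_jy_j^2\Big)
\end{equation}
is reversible, and it is the limit in law from every starting point \cite{ASZ}. For $\eps=0<\gamma$ the same holds for the gaps, with the law $\mu_n$ whose density is proportional to
\begin{equation}\label{lag}
\prod_{0\le i<j<n}(x_j-x_i)^\beta\,e^{-\beta\gamma\bar x},\qquad \bar x\doteq\frac1n\sum_{j<n}x_j.
\end{equation}

The next lemma is a form of the monotonicity in \cite{Ts}.

\begin{lemma}\label{comp}
Let $Z'$ be the gaps of a finite system $(n',\gamma',\eps')$. Let $Z$ be the gaps of a finite system $(n,\gamma,\eps)$ with $n\ge n'$, or a one-sided solution (with $\eps=0$), driven by the same noise. If $\gamma\ge\gamma'$, $\eps\ge\eps'$ and $Z(0)\le Z'(0)$, then $Z(t)\le Z'(t)$ for all $t$.
\end{lemma}
\begin{proof}
Let $\tilde F_i\ge F_i$ be \eqref{FG} computed from the first $n'$ particles. Put $A=\{i<n':Z_i>Z_i'\}$ and $\hat Z=Z\vee Z'$. By \eqref{mono}, for a.e.\ $t$,
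\[
\frac d{dt}\sum_{i<n'}(Z_i-Z_i')^+\le\sum_{i\in A}\big(\tilde F_i(Z)-\tilde F_i(Z')\big)\le\sum_{i<n'}\big(\tilde F_i(\hat Z)-\tilde F_i(Z')\big).
\]
The right side is nonpositive, since $\sum_i\tilde F_i(z)=\sum_{j<n'-1}(x_{n'-1}-x_j)^{-1}+\sum_{0<j<n'}x_j^{-1}$ decreases in $z$.
\end{proof}

\begin{proposition}\label{wp}
Let $I=\NN_0$ and $z\in\clv$.

(a) There is a pathwise unique solution $Z$ with $Z(0)=z$. It is the decreasing limit of the gaps $Z^{(n)}$ of the finite systems $(n,\gamma,0)$ started from $(x_0,\dots,x_{n-1})$.

(b) Let $Z^k$ be the gaps of finite systems $(n_k,\gamma,\eps_k)$ with initial gaps $z^k$. If $\eps_k\to0$, $z^k\to z$ and $S_2(z^k,1)\to S_2(z,1)$, then $Z^k(t)\to Z(t)$ in probability for every $t$.
\end{proposition}

Thus the one-sided gap process is a Markov process on $\clv$ that is monotone in its initial condition. We write $\PP_z$ and $\EE_z$ for its law and expectation. We will often use the scaling property that $\sigma^{-1}Z(\sigma^2t)$ is a solution with drift $\sigma\gamma$.

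We now define the candidate laws. Let $\Lambda_0<\Lambda_1<\cdots$ be the Airy$_\beta$ process, that is, the spectrum of the stochastic Airy operator of \cite{RRV}. It satisfies $\log\PP(\Lambda_0>s)\sim-\beta s^3/24$ as $s\to\infty$ \cite{RRV}, and $\Lambda_j/q_j\to1$ a.s.\ \cite{Vi}. For $\sigma\in(0,\infty)$ set
\begin{equation}\label{pisig}
\pi^\gamma_\sigma(f)\doteq\frac{\EE\big[f\big(\sigma(\Lambda_i-\Lambda_{i-1})_{i\ge1}\big)\,e^{\beta\gamma\sigma\Lambda_0}\big]}{\EE\,e^{\beta\gamma\sigma\Lambda_0}}.
\end{equation}
For $\gamma>0$ let $\pi^\gamma_\infty\doteq\lim_n\mu_n$; the limit exists by Lemma \ref{hard}. Under \eqref{lag} the points $x_1,x_2,\dots$ form a Laguerre $\beta$-ensemble. Hence under $\pi_\infty^\gamma$ they form a dilation of the hard edge process of \cite{RR} with parameter $1+2/\beta$.

Finally, let $\hat\pi_\sigma$ be the law on $\RR_+^{\ZZ}$ of the gaps under the Palm measure of Sine$_\beta$, dilated to have intensity $1/\sigma$.

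\section{Main Results}\label{sec:main}
Let $\mathbb S^\gamma\doteq(0,\infty)$ if $\gamma=0$, and $\mathbb S^\gamma\doteq(0,\infty]$ if $\gamma>0$.

\begin{theorem}\label{thm1}
Let $I=\NN_0$, $\beta>0$ and $\gamma\ge0$. A probability measure $\mu$ on $\clv$ is invariant if and only if
\[
\mu=\int_{\mathbb S^\gamma}\pi^\gamma_\sigma\,\lambda(d\sigma)
\]
for a probability measure $\lambda$ on $\mathbb S^\gamma$. In that case $\lim_jx_j/q_j$ exists $\mu$-a.s.\ and has law $\lambda$. In particular, the extremal invariant distributions are exactly $\pi^\gamma_\sigma$, $\sigma\in\mathbb S^\gamma$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $I=\ZZ$, $\beta>0$ and $\gamma=0$. A probability measure $\mu$ on $\RR_+^{\ZZ}$ is invariant if and only if
\[
\mu=\int_{(0,\infty)}\hat\pi_\sigma\,\lambda(d\sigma)
\]
for a probability measure $\lambda$ on $(0,\infty)$. In that case $\lim_{|j|\to\infty}x_j/j$ exists $\mu$-a.s.\ and has law $\lambda$. In particular, the extremal invariant distributions are exactly the $\hat\pi_\sigma$. The stationary solution with marginal $\hat\pi_\sigma$ is unique in law. Extended to $t\in\RR$, it is a measurable function of the increments of $W$, and so it is mixing in time.
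\end{theorem}

\begin{remark}[Balance of forces]
The repulsion felt by the lowest particle is $R(z)\doteq\sum_{j\ge1}x_j^{-1}$. We will see that $\pi^\gamma_\infty(R)=\gamma$, while $R=\infty$ a.s.\ under every other $\pi^\gamma_\sigma$. So $\pi_\infty^\gamma$ is the only invariant law in which the drift balances the repulsion. This parallels the interpretation of the case $a=0$ in \cite{BB}.
\end{remark}

\begin{remark}
Theorem \ref{thm2} covers every stationary weak solution, so it does not depend on a choice of construction for the bi-infinite dynamics. Invariance under shifts of the labels is part of its conclusion.
\end{remark}

\section{Proof of Theorem \ref{thm1}}\label{sec:one}

\subsection{Proof overview}
We first show that the candidate laws are invariant, and bound the mean force on the lowest particle under them (Lemmas \ref{soft} and \ref{hard}). Next we introduce the scale $\sigma_t(z)$. The main estimate, Proposition \ref{key}, compares the law of $Z(t)$ with $\pi^\gamma_{\sigma_t}$ when $\sigma_t$ is bounded. Together with the ergodic theorem this settles the case $\liminf\sigma_t<\infty$. If $\sigma_t\to\infty$, we compress the initial condition until the proposition applies, and use monotonicity to show that the mean force is at most $\gamma$. Proposition \ref{key} is proved in Section \ref{sec:key}.

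\subsection{Preliminary results}

\begin{lemma}\label{gam}
Let a positive random variable $r$ have density $r^\beta h(r)$ with $h$ log-concave. Then $\EE r^p\le C_p(\EE r)^p$ for $p\in(-1-\beta,0)\cup(1,\infty)$.
\end{lemma}
\begin{proof}
This is the classical crossing argument. Let $g$ be the Gamma density with shape $\beta+1$ and the same mean. The ratio $r^\beta h/g$ is log-concave, so it exceeds $1$ on an interval. Unless the densities agree, equality of the means forces both endpoints to lie in $(0,\infty)$. Subtracting from the convex function $r^p$ its chord through these endpoints gives $\EE r^p\le\int r^pg$.
\end{proof}

Let $\nu_n^\gamma$ be the law \eqref{gibbs} with $\eps=\eps_n\doteq\frac12n^{-1/3}$, and put $\xi_j\doteq y_j+2n^{2/3}$. Then $\nu_n^0$ is the Gaussian $\beta$-ensemble in the edge scaling. We use three known facts about $\nu_n^0$, valid for all $\beta>0$.
\begin{itemize}
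\item[(G1)] $(\xi_j)_j$ converges in law to $(\Lambda_j)_j$ \cite{RRV}.
\item[(G2)] $\limsup_n\EE\sum_j(\xi_j^2+\eta^2)^{-1}\le C\eta^{-1/2}$ for $\eta\ge1$. This is the local law of \cite{BMP} at the point $-2+\ii\eta n^{-2/3}$.
\item[(G3)] For each $\delta>0$ there is $c>0$ such that, for large $n$, with probability at least $1-e^{-n^c}$ we have $|\xi_{j-1}-q^n_j|\le n^\delta\min(j,n+1-j)^{-1/3}$ for all $j\le n$ \cite[Theorem 2.4]{BEY}. Here the rescaled semicircle quantiles satisfy $q_j^n=q_j(1+O((j/n)^{2/3}))$ and $q_j^n\ge cq_j$.
\end{itemize}
Write $R_K(z)\doteq\sum_{j=1}^Kx_j^{-1}$.

\begin{lemma}\label{soft}
(a) The densities $d\nu_n^\gamma/d\nu_n^0$ are bounded in $L^2(\nu_n^0)$, locally uniformly in $\gamma$. If $\gamma_n\to\gamma$, the gap law of $\nu_n^{\gamma_n}$ converges weakly to $\pi_1^\gamma$.

(b) For $\sigma\in(0,\infty)$ the law $\pi^\gamma_\sigma$ is invariant.

(c) $\pi_\sigma^\gamma(R_K)\le\gamma+C_K/\sigma$, where $C_K$ does not depend on $\gamma$ or $\sigma$.
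\end{lemma}
\begin{proof}
(a) The density is proportional to $e^{\beta\gamma\xi_0}$. By Pr\'ekopa's theorem $u_n(s)\doteq\nu_n^0(\xi_0>s)$ is log-concave, so $u_n(s)\le(u_n(s_1)/u_n(0))^{s/s_1}$ for $s\ge s_1>0$. Given $a>0$, (G1) and the tail of $\Lambda_0$ provide $s_1$ with $u_n(s_1)/u_n(0)\le e^{-2as_1}$ for large $n$. Thus $\sup_n\nu_n^0(e^{a\xi_0})<\infty$ for every $a>0$, and (a) follows from (G1).

(b) By scaling we may take $\sigma=1$. If $x_K\ge\eta+|\xi_0|$ then $\sum_{j\ge K}x_j^{-2}\le5\sum_j(\xi_j^2+\eta^2)^{-1}$. By (G1), (G2) and (a), the tails of the series $S_2(z,1)$ are therefore uniformly small in $\nu_n^\gamma$-probability. Hence $(z,S_2(z,1))$ converges in law to the same pair under $\pi_1^\gamma$. Invariance now follows from Skorokhod's representation and Proposition \ref{wp}(b).

(c) Again let $\sigma=1$. The gap density of $\nu_n^\gamma$ is proportional to \eqref{lag} times $\exp(-\frac{\beta\eps_n}2\sum_j(x_j-\bar x)^2)$. Integration by parts in $z_1$ gives
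\begin{equation}\label{ibp}
\nu_n^\gamma(R-\eps_n\bar x)=\gamma(1-1/n).
\end{equation}
The function $U=R-R_K-\eps_n\bar x$ decreases in $z$. By Lemma \ref{comp} the gaps are stochastically smaller under $\nu_n^\gamma$ than under $\nu_n^0$. Using \eqref{ibp} for $\gamma$ and for $0$,
\[
\nu_n^\gamma(R_K)\le\gamma-\nu_n^\gamma(U)\le\gamma-\nu_n^0(U)=\gamma+\nu_n^0(R_K)\le\gamma+K\nu_n^0(1/z_1).
\]
By Pr\'ekopa's theorem Lemma \ref{gam} applies to $z_1$ under $\nu_n^0$, and $\liminf\nu_n^0(z_1)>0$ by (G1). So the last term is bounded, and Fatou's lemma concludes the proof.
\end{proof}

Let $\bar P_t(z,\cdot)\doteq t^{-1}\int_t^{2t}\PP_z(Z(T)\in\cdot)\,dT$.

\begin{lemma}\label{hard}
Let $\gamma>0$. The laws $\mu_n$ decrease to an invariant distribution $\pi^\gamma_\infty$, and $\pi^\gamma_\infty(R)=\gamma$. If $\bar P_t(z,\cdot)$ converges weakly to $\mu$ as $t\to\infty$, and $\mu(R)\le\gamma$, then $\mu=\pi_\infty^\gamma$.
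\end{lemma}
\begin{proof}
Lemma \ref{comp} gives $\mu_{n+1}\lest\mu_n$, so we may realize these laws by a sequence $z^n\downarrow z^\infty$. As in \eqref{ibp}, $\mu_n(R)=\gamma(1-1/n)$. By monotone convergence $\EE R(z^\infty)=\gamma$. Hence $z^\infty\in\clv$ and $S_2(z^n,1)\uparrow S_2(z^\infty,1)$, and Proposition \ref{wp}(b) gives invariance.

Since $Z\le Z^{(n)}$, we have $\mu\lest\mu_n$ for every $n$, and so $\mu\lest\pi^\gamma_\infty$. The function $R$ is strictly decreasing in each gap where it is finite. Thus $\mu(R)\le\gamma$ forces equality in a monotone coupling.
\end{proof}

We turn to the scale of a configuration $z\in\clv$. For $t>0$ let $w_t$ be the unique solution of $S_2(z,w_t)=1/t$, and put
\[
\sigma_t=\sigma_t(z)\doteq t\,S_3(z,w_t)^{1/3},\qquad N_t\doteq w_t^3S_3(z,w_t),\qquad \tau_t\doteq t/\sigma_t^2.
\]
Call $t$ \emph{regular} for $z$ if $\tau_t\le N_t^{4/3}$. Replacing $(z,t)$ by $(\alpha z,\alpha^2t)$ multiplies $\sigma_t$ by $\alpha$ and leaves $N_t$ and $\tau_t$ unchanged.

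\begin{lemma}\label{scales}
For every $z\in\clv$ we have $N_t\to\infty$ and $\tau_t\ge N_t^{1/3}$, and $\tau_t$ is nondecreasing. The irregular times in $[1,\infty)$ have finite measure under $dt/t$.
\end{lemma}
\begin{proof}
Use $w=w_t$ as the variable; it increases to infinity. Both $N=\sum_j(w/(x_j+w))^3$ and $h\doteq w^2S_2$ increase to infinity. Put $\theta\doteq wS_3/S_2\le1$. Then $\tau=S_2S_3^{-2/3}=N^{1/3}/\theta$, and
\[
\frac{d\log\tau}{dw}=2\Big(\frac{S_4}{S_3}-\frac{S_3}{S_2}\Big)\ge0
\]
by Cauchy--Schwarz. Since $N=\theta h$, irregularity means $\theta<h^{-1/2}$. Also $d\log t=2\theta\,d\log w$ and $d\log h=2(1-\theta)\,d\log w$. At irregular times with $h\ge4$ we thus have $d\log t\le2h^{-1/2}\,d\log h$, which is integrable.
\end{proof}

Let $H(z)\doteq\sum_{i\ge1}i^{-2}z_i^2G_i(z)$, which is invariant under dilations. Put $L_T\doteq\lfloor N_T^{1/1000}\rfloor$ and
\[
\clb_T\doteq\Big\{\sup_{0<r\le T}\frac1r\int_{T-r}^TH(Z(s))\,ds>L_T\Big\}.
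\]

\begin{proposition}\label{key}
Fix $\bar\sigma<\infty$, $\delta>0$, and a bounded, Lipschitz, nondecreasing function $f$ of finitely many gaps. There is $N_*$ such that, whenever $z\in\clv$, $T$ is regular for $z$, $N_T\ge N_*$ and $\sigma_T\le\bar\sigma$,
\[
-\delta\le\EE_zf(Z(T))-\pi^\gamma_{\sigma_T}(f)\le\delta+2\|f\|_\infty\PP_z(\clb_T).
\]
\end{proposition}

\subsection{Completing the proof of Theorem \ref{thm1}}
Mixtures of the $\pi^\gamma_\sigma$ are invariant by Lemmas \ref{soft} and \ref{hard}. Under $\pi^\gamma_\sigma$ we have $x_j/q_j\to\sigma$ a.s. For $\sigma=\infty$ this holds because $R<\infty$ implies $x_j/j\to\infty$. The statements on $\lambda$ and on extremality will thus follow once we show that every invariant $\mu$ is such a mixture.

Let $Z$ be the stationary process with marginal $\mu$, extended to all real times. Apply It\^o's formula to $K(1-e^{-Z_i^2/K})$, take expectations, and let $K\to\infty$. This gives $\mu(z_i^2G_i)\le2+\kappa^2$, so $\mu(H)<\infty$. By the maximal ergodic theorem the stationary process $H^*(T)\doteq\sup_{r>0}r^{-1}\int_{T-r}^TH(Z(s))ds$ is a.s.\ finite. Since $L_T\to\infty$, the ergodic theorem shows that $t^{-1}\int_t^{2t}\one_{\clb_T}dT\to0$ a.s. It also shows that the occupation measures of $Z$ on $[t,2t]$ converge weakly a.s. Conditioning on $Z(0)$, we obtain for $\mu$-a.e.\ $z$
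\begin{equation}\label{erg}
\frac1t\int_t^{2t}\PP_z(\clb_T)\,dT\to0,\qquad \bar P_t(z,\cdot)\Rightarrow\mu^z .
\end{equation}
Here the $\mu^z$ are probability measures on $\RR_+^\NN$ with $\int\mu^z\mu(dz)=\mu$. As $\int_0^1Z_1^{-1}dt<\infty$, we may also assume $\mu^z(z_1=0)=0$. Fix such a $z$. It suffices to show that $\mu^z$ is a mixture of the $\pi_\sigma^\gamma$. The mixing measure is then the law of $\lim x_j/q_j$ under $\mu^z$, so it is measurable in $z$.

\emph{Case 1: $\liminf\sigma_t<\infty$.} Since $\tau_t$ is nondecreasing, $\sigma_T\le\sqrt2\sigma_t$ for $T\in[t,2t]$. Hence there are $\bar\sigma<\infty$ and $t_k\to\infty$ with $\sigma_T\le\bar\sigma$ on $[t_k,2t_k]$. By Lemma \ref{scales}, the proportion of irregular times in these intervals tends to zero. Proposition \ref{key} and \eqref{erg} give
\[
\mu^z(f)=\lim_k\frac1{t_k}\int_{t_k}^{2t_k}\pi^\gamma_{\sigma_T}(f)\,dT
\]
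for all $f$ as in the proposition, and these functions determine measures. The map $\sigma\mapsto\pi^\gamma_\sigma$ is weakly continuous on $[0,\bar\sigma]$ if we let $\pi^\gamma_0$ be the point mass at the zero sequence. Passing to a subsequence, we get $\mu^z=\int\pi^\gamma_\sigma\lambda(d\sigma)$ for some $\lambda$ on $[0,\bar\sigma]$. Finally $\lambda(\{0\})=0$, because $\mu^z(z_1=0)=0$.

\emph{Case 2: $\sigma_t\to\infty$.} Then $\tau_t\le t$ eventually, so there are $s_k\to\infty$ with $\tau_{2s_k}\le4\tau_{s_k}$. On $[s_k,2s_k]$ the ratio $\sigma_s/\sigma_{s_k}$ lies in $[1/2,2]$. Fix $a>0$, and put
\[
\alpha_k\doteq a/\sigma_{s_k},\qquad t_k\doteq\alpha_k^2s_k=a^2\tau_{s_k}.
\]
Then $\alpha_k\le1$ eventually, and $t_k\to\infty$. By scaling, $\sigma_T(\alpha_kz)\in[a/2,2a]$ for $T\in[t_k,2t_k]$. Moreover $N_T(\alpha_kz)\to\infty$ uniformly on these intervals, and all but a vanishing proportion of their points are regular for $\alpha_kz$.

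Apply the lower bound in Proposition \ref{key}, with initial condition $\alpha_kz\le z$, to $f=-(R_K\wedge M)$. By monotonicity and Lemma \ref{soft}(c),
\[
\mu^z(R_K\wedge M)\le\limsup_k\bar P_{t_k}(\alpha_kz,R_K\wedge M)\le\gamma+2C_K/a.
\]
Letting $a\to\infty$ and then $M,K\to\infty$ gives $\mu^z(R)\le\gamma$. This is impossible if $\gamma=0$. If $\gamma>0$, then $\mu^z=\pi^\gamma_\infty$ by Lemma \ref{hard}. \qed

\subsection{Proof of Proposition \ref{key}}\label{sec:key}
Write $N=N_T$, $L=L_T$ and $w=w_T$. By scaling we may assume $\sigma_T=1$. This replaces $\gamma$ by a drift, still denoted by $\gamma$, that lies in a fixed compact interval. It replaces $f$ by a function with a bounded Lipschitz constant. All estimates below are uniform over such drifts and hold for $L$ large. We now have
\begin{equation}\label{norm}
S_2(z,w)=T^{-1},\qquad S_3(z,w)=T^{-3},\qquad w=N^{1/3}T,\qquad N^{1/3}\le T\le N^{4/3}.
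\end{equation}
Set
\[
n_0\doteq L^7,\qquad n_1\doteq L^{30},\qquad n_2\doteq L^{99},\qquad J\doteq[T-2L^{11},T].
\]
We say that a finite system $Y$ is \emph{rigid with scale} $\varsigma$ if, at all times in $J$ and for all $n_0\le k\le l\le n_2$,
\begin{equation}\label{rigid}
|Y_l-Y_k-\varsigma(q_l-q_k)|\le C_0/L,\qquad \sum_{j>n_2}(Y_j-Y_{2n_0})^{-2}\le C_0L^{-33}.
\end{equation}
Here $C_0$ is a large constant, fixed by the proofs below.

In the next two lemmas $Y$ is the finite system $(n,\gamma,0)$ started from $(x_j)_{j<n}$. For $\zeta$ in the upper half plane let
\[
m_t(\zeta)\doteq\sum_j\frac1{Y_j(t)-\zeta},\qquad \Phi_t(\zeta)\doteq-\sum_j\log(Y_j(t)-\zeta),\qquad \Psi_t(\zeta)\doteq\im\Phi_t(\zeta)-\im\zeta\,\re m_t(\zeta).
\]
With $\theta_j\doteq-\arg(Y_j-\zeta)\in(0,\pi)$ we have $\Psi_t=\sum_j(\theta_j-\sin\theta_j\cos\theta_j)$ and $\im\zeta\,\im m_t=\sum_j\sin^2\theta_j$. Since $|\theta-\sin\theta\cos\theta-\pi\one_{\{\theta\ge\pi/2\}}|\le\pi\sin^2\theta$,
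\begin{equation}\label{count}
\big|\Psi_t(\zeta)-\pi\,\#\{j:Y_j(t)\le\re\zeta\}\big|\le\pi\im\zeta\,\im m_t(\zeta).
\end{equation}

\begin{lemma}\label{char}
Fix $\zeta$ with $b\doteq\im m_0(\zeta)\ge L^2$ and $\im\zeta\le N^2$. Put $\zeta_t\doteq\zeta-tm_0(\zeta)$ and $\eta_t\doteq\im\zeta_t$. With probability at least $1-e^{-cL}$, for all $t$ with $\eta_t\ge1/L$,
\[
|m_t(\zeta_t)-m_0(\zeta)|\le L/\eta_t,\qquad |\Psi_t(\zeta_t)-\Psi_0(\zeta)|\le CL.
\]
\end{lemma}
\begin{proof}
Let $\Delta_t\doteq m_t(\zeta_t)-m_0(\zeta)$ and $a_j\doteq Y_j(t)-\zeta_t$. It\^o's formula and symmetrization of the pair terms give
\begin{align}
d\Delta_t&=\Big[\Delta_tm_t'+\frac{\kappa^2-1}2m_t''-\frac\gamma{a_0^2}\Big]dt-\kappa\sum_j\frac{dB_j}{a_j^2},\label{dDelta}\\
d\Phi_t(\zeta_t)&=\Big[\frac{\Delta_t^2-m_0(\zeta)^2}2+\frac{\kappa^2-1}2m_t'-\frac\gamma{a_0}\Big]dt-\kappa\sum_j\frac{dB_j}{a_j},\label{dPhi}
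\end{align}
where $m_t'$ and $m_t''$ are evaluated at $\zeta_t$. Stop when $\eta_t=1/L$ or $|\Delta_t|=L/\eta_t$. Until then $\im m_t(\zeta_t)\le b+L/\eta_t\le2b$, so $\sum_j|a_j|^{-k}\le2b\eta_t^{1-k}$ for $k\ge2$. Note also that $d\eta_t=-b\,dt$.

The second and third drift terms in \eqref{dDelta} integrate to $O(1/\eta_t)$. The martingale has quadratic variation at most $\kappa^2/\eta_t^2$. Apply the exponential martingale inequality on each of the $O(\log N)$ dyadic ranges of $\eta_t$. Outside an event of probability $e^{-cL}$, these three terms are together at most $\sqrt L/\eta_t$ in modulus. Next, $|m_t'|\le k_t\doteq b/\eta_t+L/\eta_t^2\le2b/\eta_t$, and
\[
\exp\int_s^tk_u\,du\le\frac{\eta_s}{\eta_t}e^{L/(b\eta_t)}\le e\,\frac{\eta_s}{\eta_t}.
\]
Gronwall's inequality yields
\[
|\Delta_t|\le\frac{\sqrt L}{\eta_t}+\int_0^t\frac{\sqrt L}{\eta_s}\,\frac{2b}{\eta_s}\,\frac{e\eta_s}{\eta_t}\,ds=\frac{\sqrt L}{\eta_t}\Big(1+2e\log\frac{\eta_0}{\eta_t}\Big)<\frac L{\eta_t}.
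\]
So the process is stopped only when $\eta_t=1/L$, which proves the first bound.

In \eqref{dPhi} we have $\int_0^t|\Delta_s|^2ds\le L^2/(b\eta_t)\le L$. The integrals of $|m_s'|$ and $\gamma/|a_0|$, and the quadratic variation, are $O(\log N)$. Hence, outside another event of probability $e^{-cL}$,
\[
\im\Phi_t(\zeta_t)=\im\Phi_0(\zeta)-tb\re m_0(\zeta)+O(L).
\]
Subtracting $\eta_t\re m_t(\zeta_t)=(\eta_0-tb)\re m_0(\zeta)+O(L)$ gives the second bound.
\end{proof}

\begin{lemma}\label{rig}
For all sufficiently large $n$, depending on $z$ and $T$, the system $Y$ is rigid with scale $1$ with probability at least $1-e^{-cL}$.
\end{lemma}
\begin{proof}
Take $\zeta=-w+Tp$ with $|p|\le L^{35}$ and $\im p>0$. Then $|Tp|/w=|p|N^{-1/3}$. We expand $m_0$ at $-w$, using \eqref{norm} and $S_{k+1}\le S_k/w$. For $n$ large the truncation of $S_2$ and $S_3$ is negligible, and
\[
m_0(\zeta)=m_0(-w)+p+p^2/T+O(L^{105}N^{-1/3}/T).
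\]
For $t=T-s\in J$ put $E_t\doteq-w-tm_0(-w)+s^2/4$. Since $N^{1/3}\ge L^{333}$,
\begin{equation}\label{taylor}
\zeta_t=E_t-(p-s/2)^2+O(L^{-200}),\qquad b=\im p+O(L^{-200}).
\end{equation}
At time zero $\theta_j=T\im p\,(x_j+w)^{-1}(1+O(|p|N^{-1/3}))$, and therefore
\begin{equation}\label{psi0}
\Psi_0(\zeta)=\tfrac23(\im p)^3+O(1).
\end{equation}
Apply Lemma \ref{char} to all $p\in L^{-100}(\ZZ+\ii\ZZ)$ with $|p|\le L^{35}$ and $\im p\ge2L^2$. There are polynomially many such points, so all the conclusions hold simultaneously with probability at least $1-e^{-cL}$.

Let $t\in J$ and $L^{9/2}\le q\le L^{67}$. Choose the grid point $p$ nearest to $s/2+\ii\sqrt{q+2\ii/L}$. By \eqref{taylor}, $\zeta_t=E_t+q+2\ii/L+O(L^{-60})$. Then \eqref{count}, \eqref{psi0} and Lemma \ref{char} give
\[
\pi\,\#\{j:Y_j(t)\le\re\zeta_t\}=\tfrac23q^{3/2}+O(\sqrt q/L).
\]
Recall that $\frac23q_j^{3/2}=\pi j$. Taking $q=q_j\pm C/L$ with $C$ large, we obtain $|Y_j(t)-E_t-q_j|\le2C/L$ for $n_0\le j\le n_2$. This proves the first part of \eqref{rigid}.

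Now choose $p$ nearest to $s/2+\ii\sqrt{\ii L^{66}}$, so that $\zeta_t=E_t+\ii L^{66}+O(1)$. Then
\[
\sum_j|Y_j-\zeta_t|^{-2}=\im m_t(\zeta_t)/\eta_t\le2b/\eta_t\le CL^{-33}.
\]
For $j>n_2$ the first part gives $Y_j-Y_{2n_0}\ge cL^{66}$, and hence $|Y_j-\zeta_t|\le C(Y_j-Y_{2n_0})$. The second part of \eqref{rigid} follows.
\end{proof}

The next lemma is a pathwise statement.

\begin{lemma}\label{maxp}
Let $Y$ and $Y'$ be finite systems on $J$ with the same noise and drift $\gamma$, and with confinement parameters at most $L^{-33}$. Suppose they are rigid with scales $\varsigma,\varsigma'\in[1/2,2]$, where $\varsigma'-\varsigma\ge1/L$. For a constant $C_1$, suppose that $Y_{n_0}-Y_0\le C_1L^{20}$ at some time $s\in J$ with $s\le T-L^{11}$. Suppose also that one of the two systems satisfies this bound throughout $J$. Then, for $L$ large, $Z_i(T)\le Z_i'(T)+2C_0/L$ for all $i\le n_0$.
\end{lemma}
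\begin{proof}
Let $u_j\doteq Y_j-Y_j'$ and $M\doteq\max_{0\le i\le j\le n_2}(u_j-u_i)$. The noise cancels, so $M$ is absolutely continuous. At a.e.\ time no particles collide, and $\dot M=\dot u_j-\dot u_i$ for a maximizing pair $(i,j)$. By rigidity,
\begin{equation}\label{slope}
u_l-u_k\le-(q_l-q_k)/L+2C_0/L,\qquad n_0\le k\le l\le n_2.
\end{equation}
In particular $M(s)\le2C_1L^{20}$.

Consider a time at which $2C_0/L<M\le3C_1L^{20}$. Then \eqref{slope} implies $i<n_0$. It also implies $j\le2n_0$, since otherwise $u_j<u_{n_0}$. The hypotheses and rigidity give $Y_{2n_1}-Y_0\le CL^{20}$.

Put $d\doteq Y_j-Y_i$ and $d'\doteq Y_j'-Y_i'=d-M$. For $l\notin[i,j]$ let $b_l$ be the distance from $Y_l$ to $[Y_i,Y_j]$, and define $b_l'$ similarly. The repulsive part of the drift of $d$ is
\[
\frac2d+\sum_{i<l<j}\Big(\frac1{Y_j-Y_l}+\frac1{Y_l-Y_i}\Big)-\sum_{l\notin[i,j]}\frac d{b_l(b_l+d)}.
\]
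By maximality $u_i\le u_l\le u_j$ for $i<l<j$. So each positive term is at most the corresponding term for $Y'$. Maximality also gives $b_l\le b_l'$ for $l<i$ and for $j<l\le n_2$. For such $l$,
\[
\frac d{b_l(b_l+d)}-\frac{d'}{b_l'(b_l'+d')}\ge\frac d{b_l(b_l+d)}-\frac{d'}{b_l(b_l+d')}\ge\frac M{(b_l+d)^2}.
\]
The terms with $l>n_2$ and the confinement contribute at most $Cd'L^{-33}$ to $\dot M$, by \eqref{rigid} for $Y'$. The terms containing $\gamma$ cancel. Keeping only $n_1<l\le2n_1$, we get
\[
\dot M\le-Mn_1(CL^{20})^{-2}+CL^{-13}\le-cL^{-10}M.
\]
Thus $M$ stays below $2C_1L^{20}$ after time $s$, and decays at rate $cL^{-10}$ whenever it exceeds $2C_0/L$. As $T-s\ge L^{11}$, we conclude that $M(T)\le2C_0/L$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{key}.}
Let $\varsigma_\pm\doteq1\pm1/L$ and $n'\doteq\lfloor N\rfloor$. On $J$, let $Y^\pm$ be stationary finite systems $(n',\gamma,\eps_{n'}\varsigma_\pm^{-2})$ driven by $B$, with initial conditions independent of $B$. Their marginals are the dilations of $\nu_{n'}^{\varsigma_\pm\gamma}$ by $\varsigma_\pm$.

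We claim that, with probability tending to one, $Y^\pm$ is rigid with scale $\varsigma_\pm$ and $Y^\pm_{n_0}-Y_0^\pm\le L^{20}$ throughout $J$. On a time grid of mesh $L^{-4}$ this follows from (G3) with $\delta=1/2000$, Lemma \ref{soft}(a) and a union bound. To pass to all times we use the forward--backward decomposition of \cite{LZ}. By reversibility the time reversal of $Y^\pm$ solves the same equation, with other Brownian motions. Subtracting the two equations shows that each increment of $Y_j^\pm$ is $\kappa/2$ times a difference of two Brownian increments. So all particles move by at most $1/L$ between grid times, outside an event of probability $e^{-cL}$. The claim follows.

By Lemma \ref{rig}, with probability at least $1-e^{-cL}$ the truncated system $Y=Y^{(n)}$ is rigid for infinitely many $n$. We work on the intersection of these events and let $n\to\infty$ along such values. Lemma \ref{maxp} for the pair $(Y^-,Y^{(n)})$ and Proposition \ref{wp}(a) give
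\begin{equation}\label{lower}
Z_i^-(T)\le Z_i(T)+2C_0/L,\qquad i\le n_0.
\end{equation}

Off $\clb_T$ there is $s\in[T-2L^{11},T-L^{11}]$ at which all gaps are positive and $H(Z(s))\le2L$. For $i\le n_0$ we have $G_i\ge\sum_{j>n_0}x_j^{-2}$. Hence, for large $n$, the configuration $Z^{(n)}(s)$ satisfies
\[
\max_{i\le n_0}z_i^2\sum_{n_0<j\le n_1}x_j^{-2}\le3Ln_0^2.
\]
If $x_{n_0}>x_{n_1}-x_{n_0}$, the left side would be at least $(n_1-n_0)/(4n_0^2)$. This is impossible, because $n_1=L^{30}$ and $Ln_0^4=L^{29}$. So $x_{n_0}\le x_{n_1}-x_{n_0}\le CL^{20}$ by rigidity. Lemma \ref{maxp} for the pair $(Y^{(n)},Y^+)$ now gives, off $\clb_T$,
\begin{equation}\label{upper}
Z_i(T)\le Z_i^+(T)+2C_0/L,\qquad i\le n_0.
\end{equation}
By Lemma \ref{soft}(a), the laws of $Z^\pm(T)$ approach $\pi_1^\gamma$ as $N\to\infty$, uniformly for $\gamma$ in compact sets. The proposition follows from \eqref{lower} and \eqref{upper}. \qed

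\section{Proof of Theorem \ref{thm2}}\label{sec:two}
Throughout this section $I=\ZZ$, $\gamma=0$ and $p\doteq1+\beta/2$.

\subsection{Proof overview}
We couple a given stationary solution with stationary Sine$_\beta$ solutions of all rational spacings. For each spacing, nonnegative variables $D_i$ measure the rate at which discrepancies of opposite signs annihilate. Lemma \ref{flux} shows that $\sum_iD_i<\infty$. Lemma \ref{dich} deduces that one sign dominates in every large window. Using this for all spacings at once, Lemma \ref{zero} shows that $D_i=0$. The unknown gaps are then comparable with every member of the reference family, and this identifies them.

\subsection{Preliminary results}

\begin{lemma}\label{sine}
For each $\sigma>0$ there is a stationary solution $Z^\sigma$ with marginal $\hat\pi_\sigma$. This law is invariant under shifts of the labels. Under it $\EE z_i=\sigma$, $\EE z_i^{-p}<\infty$, $F_i$ is integrable with mean zero, and $x_j/j\to\sigma$ a.s.\ as $|j|\to\infty$.
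\end{lemma}
\begin{proof}
By scaling we may take $\sigma=1$. Consider Dyson Brownian motion with $n\ge3$ particles on a circle of length $n$ \cite{CL2}, lifted periodically to the line. By the partial fraction expansion of the cotangent, its gaps solve \eqref{gap} with $n$-periodic noise. We start them from the reversible law, whose density on $\{z_1+\dots+z_n=n\}$ is proportional to $\prod_{0\le i<j<n}\sin^\beta(\pi(x_j-x_i)/n)$. This law is shift invariant. It is the Palm law of the circular $\beta$-ensemble, which converges to Sine$_\beta$ \cite{KS,Na}. The intensities are all equal to one, so the Palm laws converge as well \cite{Ka}.

The function $\sin(\pi r/n)/r$ is log-concave on $(0,n)$. By Pr\'ekopa's theorem and Lemma \ref{gam}, $\EE z_i^{-p}+\EE z_i^2\le C$ uniformly in $n$. The Hessian of minus the log density dominates the form $\beta\sum_iv_i^2/z_i^2$. The Brascamp--Lieb inequality \cite{BL} therefore gives $\operatorname{Var}(x_j)\le Cj$ for $0<j<n$. These bounds pass to the limit, and the ergodic theorem then gives $x_j/j\to1$.

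Let $e_k\doteq\EE x_k^{-1}$, which is at most $C/k$ by convexity. Shift invariance gives, for finite $n$ and in the limit,
\begin{equation}\label{tail}
\EE\sum_{j\ge i+k}\frac{z_i}{(x_j-x_{i-1})(x_j-x_i)}=\sum_{l\ge k}(e_l-e_{l+1})=e_k .
\end{equation}
The same holds for the particles on the left. Taking $k=1$ shows that $F_i$ is integrable with mean zero.

The gap processes are tight, by the forward--backward decomposition used in Section \ref{sec:key}. Each term of $F_i$ is continuous on positive sequences, and is bounded by $2/z_i$ or $1/z_{i\pm1}$. It is therefore bounded in $L^p$. By \eqref{tail} the tails of the series are uniformly small in $L^1$. So we may pass to the limit in the integrated equation along a subsequence, and we obtain a stationary solution.
\end{proof}

Let $Z$ be any stationary solution, extended to all real times. By \eqref{gap} the increments of $W$ are functions of $Z$, and their law is the same for all solutions. Construct $Z$ and $Z^\sigma$, for all rational $\sigma>0$, with common increments of $W$ and conditionally independent given these increments. The whole family is then stationary in time. Each difference $Z_i-Z_i^\sigma$ is absolutely continuous, with derivative $F_i(Z)-F_i(Z^\sigma)$.

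Write $z\doteq Z(0)$ and $y^\sigma\doteq Z^\sigma(0)$. By stationarity, all these gaps are a.s.\ positive and all the $F_i$ are a.s.\ finite. Fix $\sigma$, abbreviate $y=y^\sigma$, and let $\hat z\doteq z\vee y$, with positions $\hat x_j$. Define
\[
D_i\doteq\begin{cases}F_i(\hat z)-F_i(z)&\text{if }z_i>y_i,\\ F_i(\hat z)-F_i(y)&\text{if }z_i\le y_i.\end{cases}
\]
By \eqref{mono}, $D_i\ge0$. Evaluating the same expressions at time $t$, we have for a.e.\ $t$
\begin{equation}\label{diss}
\frac d{dt}(Z_i-Z_i^\sigma)^+=F_i(Z\vee Z^\sigma)-F_i(Z^\sigma)-D_i .
\end{equation}
The right side is at most $2/Z_i^\sigma+|F_i(Z^\sigma)|$, which is integrable. If the derivative of a stationary absolutely continuous process $X$ has an integrable positive part, then it is integrable with mean zero. To see this, take expectations of the increments of $K\arctan(X/K)$ and let $K\to\infty$. It follows that $D_i$ and $F_i(\hat z)$ are integrable, and
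\begin{equation}\label{mean}
\EE D_i=\EE F_i(\hat z).
\end{equation}

Fix a smooth $\phi:\RR\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes off $[-2,2]$. Put $\psi_k\doteq\phi(k/n)-\phi((k+1)/n)$. For an integer $K\ge3$ let
\[
\clf_{n,K}\doteq\sum_{-Kn\le k<l\le Kn}\frac{\psi_l-\psi_k}{\hat x_l-\hat x_k}.
\]

\begin{lemma}\label{flux}
We have $\sum_i\phi(i/n)F_i(\hat z)\le\clf_{n,K}$. For $\delta>0$, the terms of $\clf_{n,K}$ with $l-k\le\delta n$ have an absolute sum whose $L^p$ norm is at most $C_{K,\sigma}\delta$. In particular $\clf_{n,K}$ is bounded in $L^p$ as $n\to\infty$, and $\sum_{i\in\ZZ}D_i<\infty$ a.s.
\end{lemma}
\begin{proof}
Deleting the particles with labels outside $[-Kn,Kn]$ increases each $F_i$ with $|i|\le2n$. For the remaining finite configuration, $F_i=V_i-V_{i-1}$ with $V_k=\sum_{l\ne k}(\hat x_k-\hat x_l)^{-1}$. Summation by parts gives $\sum_i\phi(i/n)F_i=\sum_k\psi_kV_k=\clf_{n,K}$.

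Since $|\psi_l-\psi_k|\le C(l-k)/n^2$ and $\hat z\ge y$, convexity gives
\[
\frac{|\psi_l-\psi_k|}{\hat x_l-\hat x_k}\le\frac C{n^2}\cdot\frac1{l-k}\sum_{k<i\le l}\frac1{y_i}.
\]
The right side has $L^p$ norm at most $C_\sigma/n^2$, and counting pairs gives the stated bounds. Finally, \eqref{mean} gives $\sum_{|i|\le n}\EE D_i\le\EE\clf_{n,3}\le C_\sigma$.
\end{proof}

Let $e_n^\pm(\sigma)\doteq n^{-1}\sum_{|i|\le n}(z_i-y_i^\sigma)^\pm$.

\begin{lemma}\label{dich}
For every rational $\sigma>0$, $\min(e_n^+(\sigma),e_n^-(\sigma))\to0$ a.s.
\end{lemma}
\begin{proof}
Let $i$ satisfy $z_i\le y_i$. Denote by $b_j\le\hat b_j$ the distances from particle $j$ to the $i$-th gap in the configurations $y$ and $\hat z$. Then
\begin{equation}\label{Dsum}
D_i=y_i\sum_{j\ne i-1,i}\Big[\frac1{b_j(b_j+y_i)}-\frac1{\hat b_j(\hat b_j+y_i)}\Big].
\end{equation}
Suppose $|i|\le n$ and $2n<j\le3n$. Every other gap in $[-n,n]$ lies between the $i$-th gap and one of the particles $\pm j$. Therefore
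\[
(\hat b_j-b_j)+(\hat b_{-j}-b_{-j})\ge ne_n^+ .
\]
For large $n$ we also have $b_{\pm j}+y_i\le5\sigma n$ for all such $i,j$, by Lemma \ref{sine}. Each bracket in \eqref{Dsum} is at least $(b_j+y_i)^{-2}(1-b_j/\hat b_j)$. So the terms $j$ and $-j$ together contribute at least $c_\sigma y_in^{-2}\min(e_n^+,1)$.

Now sum over these $j$ and $i$, using $\sum_{|i|\le n}y_i\one_{\{z_i\le y_i\}}\ge ne_n^-$. The total is at least $c_\sigma e_n^-\min(e_n^+,1)$. For $n$ running through the powers of $2$, the ranges of $j$ are disjoint. Lemma \ref{flux} thus gives
\[
\sum_{n=2^k}e_n^-\min(e_n^+,1)<\infty\quad\text{a.s.}
\]
This proves the claim along powers of $2$. It extends to all $n$ because $ne_n^\pm$ is nondecreasing.
\end{proof}

\begin{lemma}\label{zero}
Almost surely, for every rational $\sigma>0$, all the $D_i$ vanish, and either $z\le y^\sigma$ or $z\ge y^\sigma$.
\end{lemma}
\begin{proof}
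Fix $\sigma$ and $K$. Work at a sample point where Lemma \ref{dich} and the law of large numbers of Lemma \ref{sine} hold for all rational spacings. Every sequence of values of $n$ has a subsequence along which, for each rational $\sigma'$, either $e^+_{Kn}(\sigma')\to0$ or $e^-_{Kn}(\sigma')\to0$.

Consider the averages of $z_i$ over $an<i\le bn$, for $-K\le a<b\le K$. In the first case their upper limits are all at most $\sigma'$. In the second case their lower limits are all at least $\sigma'$. Since $\sigma'$ is arbitrary, these averages converge to a limit $\sigma_*\in[0,\infty]$ that does not depend on $a,b$. Now $\hat z=y+(z-y)^+=z+(z-y)^-$. By the alternative for $\sigma'=\sigma$, the averages of $\hat z_i$ converge to a common limit $\hat\sigma\in[\sigma,\infty]$, equal to $\sigma$ or $\sigma_*$.

Positions are monotone in the labels, so this convergence is uniform over $b-a\ge\delta$. Along the subsequence, the part of $\clf_{n,K}$ with $l-k>\delta n$ therefore converges to $\mathcal I_{K,\delta}/\hat\sigma$, where
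\[
\mathcal I_{K,\delta}\doteq\iint_{-K\le a,\ a+\delta<b\le K}\frac{\phi'(a)-\phi'(b)}{b-a}\,da\,db .
\]
Its upper limit along the full sequence is thus a.s.\ at most $|\mathcal I_{K,\delta}|/\sigma$. By \eqref{mean}, Lemma \ref{flux} and uniform integrability,
\[
\sum_i\EE D_i\le\limsup_n\EE\clf_{n,K}\le|\mathcal I_{K,\delta}|/\sigma+C_{K,\sigma}\delta .
\]
As $\delta\to0$,
\[
\mathcal I_{K,\delta}\to\int\phi'(a)\log\frac{K-a}{K+a}\,da=\int\phi(a)\frac{2K}{K^2-a^2}\,da\le\frac CK .
\]
Letting $K\to\infty$ shows that all the $D_i$ vanish. If $z_i\le y_i$ for some $i$, then $D_i=0$ and \eqref{mono} imply $\hat z=y$, that is, $z\le y$. Otherwise $z\ge y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Mixtures of the $\hat\pi_\sigma$ are invariant: choose $\sigma$ independently and rescale the solution $Z^1$. For the converse we keep the coupling above.

By Lemma \ref{zero} and the law of large numbers, $x_j(z)/j$ converges as $|j|\to\infty$ to some $\Sigma\in[0,\infty]$. Moreover, for rational $\sigma$ and $\sigma'$,
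\begin{equation}\label{sand}
y^\sigma\le z\le y^{\sigma'}\qquad\text{whenever }\sigma<\Sigma<\sigma',
\end{equation}
and each inequality holds under its own condition. Applying Lemma \ref{zero} to the reference solutions themselves shows that $y^\sigma$ is nondecreasing in $\sigma$. Since $y^\sigma$ has the law of $\sigma y^1$, it tends to $0$ as $\sigma\to0$ and to $\infty$ as $\sigma\to\infty$. The gaps $z_i$ are positive and finite, so $\Sigma\in(0,\infty)$ a.s.

We next show that $\Sigma$ is conserved. Let $\Sigma(t)$ be the corresponding limit at time $t$, and put
\[
U_n(t)\doteq\frac1n\sum_i\phi(i/n)\big(Z_i(t)-Z_i^\sigma(t)\big)^+ .
\]
The sum $\sum_i\phi(i/n)F_i(\hat z)$ has mean zero, by \eqref{mean} and Lemma \ref{zero}. It is at most $\clf_{n,3}$, so it is bounded in $L^1$. The same argument applies with $y$ in place of $\hat z$. Thus \eqref{diss} gives $\EE|U_n(t)-U_n(0)|\le C_\sigma|t|/n$. By Lemma \ref{zero}, $U_n(t)\to(\Sigma(t)-\sigma)^+\int\phi$ a.s. As $\sigma$ is an arbitrary rational, $\Sigma(t)=\Sigma(0)$ a.s.

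For bounded measurable $h$, the conditional expectation of $h(\Sigma)$ given the increments of $W$ is therefore invariant under time shifts. These increments are ergodic, so it is constant. By conditional independence, $\Sigma$ is independent of the family $(y^\sigma)$.

For real $\sigma>0$ let $y^{\sigma-}\le y^{\sigma+}$ be the monotone limits along rationals. Both have law $\hat\pi_\sigma$, so they agree a.s.\ for each fixed $\sigma$. By independence $y^{\Sigma-}=y^{\Sigma+}$ a.s., and by \eqref{sand} both equal $z$. Hence the conditional law of $z$ given $\Sigma$ is $\hat\pi_\Sigma$. This proves the representation. The statements on $\lambda$ and on extremality follow, since $\Sigma=\sigma$ a.s.\ under $\hat\pi_\sigma$.

Finally, suppose $Z$ has marginal $\hat\pi_1$. Then $z=y^1$, and so $Z=Z^1$ by stationarity and continuity. This gives uniqueness in law. Two processes that are equal, and conditionally independent given the increments of $W$, are measurable functions of those increments. The increments are mixing, and hence so is $Z$. Other values of $\sigma$ follow by scaling. \qed

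\appendix
\section{Proof of Proposition \ref{wp}}
For $w\ge1$ write $S_k=S_k(Z(t),w)$ and $Q\doteq\sum_{j\ge1}w/(x_j(x_j+w))$. In a finite system, It\^o's formula and symmetrization of the pair terms give
\begin{equation}\label{dS}
\begin{split}
dS_2={}&\Big[S_2^2-2QS_3+\frac2wS_3-3S_4+6\kappa^2(S_4-w^{-4})+2\gamma(S_3-w^{-3})+2\eps(S_2-wS_3)\Big]dt\\
&-2\kappa\sum_{j\ge1}(x_j+w)^{-3}(dB_j-dB_0).
\end{split}
\end{equation}

\emph{An a priori bound.} Since $S_{k+1}\le S_k/w$,
\[
d\log S_2\le(S_2+C/w+2\eps)dt+dM,\qquad d\langle M\rangle\le8\kappa^2w^{-2}dt.
\]
If $T(eS_2(0)+C/w+2\eps)\le1/2$, Doob's inequality gives $\PP(\sup_{t\le T}S_2>eS_2(0))\le CT/w^2$. Under the hypotheses of (b) we have $S_2(z^k,w)\to S_2(z,w)$ for each $w$, and $S_2(z,w)\to0$ as $w\to\infty$. Also $S_2(\cdot,1)\le w^2S_2(\cdot,w)$. Hence
\begin{equation}\label{tight}
\lim_{K\to\infty}\limsup_k\PP\Big(\sup_{t\le T}S_2(Z^k(t),1)>K\Big)=0.
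\end{equation}
This applies in particular to the truncations $Z^{(n)}$. From now on $w=1$.

\emph{Existence.} By Lemma \ref{comp}, $Z^{(n)}$ decreases to a limit $Z$. By \eqref{tight}, $\sup_{t\le T}S_2(Z(t),1)<\infty$ a.s. Since $S_3\ge1$, \eqref{dS} and \eqref{tight} show that $\int_0^TQ\,dt$ is tight in $n$. As $1/z_1\le Q+1$, monotone convergence gives $\int_0^TZ_1^{-1}dt<\infty$.

Next, $z_iG_i\ge1/z_{i+1}-1/z_i$, so the equation for the $i$-th gap gives
\[
\int_0^T\frac{dt}{Z^{(n)}_{i+1}}\le3\int_0^T\frac{dt}{Z_i^{(n)}}+z_i+\kappa W_i(T).
\]
By induction, all the $1/Z_i$ are locally integrable. The terms of $Z_i^{(n)}G_i(Z^{(n)})$ with $j<i-1$ are at most $1/Z_{i-1}$. A term with $j>i$ is at most both $1/Z_{i+1}$ and $Z_i^{(i+1)}(x_j(Z)-x_i(Z))^{-2}$. The sum of these bounds, taking the smaller one for each $j>i$, is integrable on $[0,T]$. By dominated convergence $Z$ satisfies \eqref{gap} in integral form. In particular it is continuous, and so it is a solution.

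\emph{Formula \eqref{dS} holds for every solution, with $\eps=0$.} Let $h_r(x)\doteq(1+x)^{-2}\chi(x/r)$, where $r\ge1$ and $\chi$ is a smooth cutoff equal to $1$ near $0$. After localization only boundedly many particles lie in the support of $h_r$, so It\^o's formula applies to $\sum_jh_r(x_j)$. With $k_r(x)\doteq x^2h_r'(x)$, the repulsion contributes the drift
\[
\sum_{j\ge1}\frac{2h_r'(x_j)}{x_j}+\sum_{1\le i<j}\frac{k_r(x_j)-k_r(x_i)}{x_ix_j(x_j-x_i)}.
\]
Uniformly in $r$ we have $|k_r'(x)|\le Cx(1+x)^{-3}$. The $(i,j)$ term is therefore at most $Cx_i^{-1}(1+x_i)^{-1}(1+x_j)^{-2}$ in modulus. So the whole expression is dominated termwise by a series with sum at most $CQS_2$. This is locally integrable in time, since $Q\le(1+1/Z_1)S_2$. The other drift terms and the quadratic variation are dominated by $C(1+S_2)^2$. Letting $r\to\infty$ gives \eqref{dS}.

\emph{Uniqueness and part (b).} Let $\bar Z^k$ be the gaps of the finite system $(n_k,\gamma,0)$ started from $z\vee z^k$. Let $X$ be either $Z^k$ or an arbitrary solution started from $z$. By Lemma \ref{comp}, $X\le\bar Z^k$. Hence $\Delta\doteq S_2(X,1)-S_2(\bar Z^k,1)$ is nonnegative, and $\Delta(0)\to0$ by dominated convergence and the hypothesis.

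The corresponding differences of $S_3$ and of $S_4$ lie in $[0,2\Delta]$. The product $QS_3$ decreases in the gaps, so the singular term in \eqref{dS} has a favourable sign. Up to the time $\varrho$ at which $S_2(X,1)$ reaches $K$, the drift of $\Delta$ is thus at most $(2K+C)\Delta+2K\eps_k$. Gronwall's inequality gives
\[
\EE\Delta(t\wedge\varrho)\le e^{(2K+C)t}\big(\Delta(0)+2K\eps_kt\big)\to0.
\]
By \eqref{tight}, or by the definition of a solution, $\Delta(t)\to0$ in probability. Each difference $(1+x_j(X))^{-2}-(1+x_j(\bar Z^k))^{-2}$ lies in $[0,\Delta]$. Taking for $z^k$ the truncations of $z$ shows that every solution equals $\lim_nZ^{(n)}$, which completes (a). Using both choices of $X$ gives (b). \qed

\end{document}
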